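\documentclass[acmsmall,screen,nonacm]{acmart}
\usepackage{amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TM}{\mathcal{M}}
\newcommand{\triple}[3]{\langle\!\langle #1\rangle\!\rangle\;#2\;\langle\!\langle #3\rangle\!\rangle}
\newcommand{\proofcase}[1]{\smallskip\noindent\textbf{Case} #1.}
\setcopyright{none}

\begin{document}

\title{Undecidability with One Sign Test: Stability of Two-Piece Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability of a linear system can be read off its eigenvalues. For piecewise affine systems it is undecidable, but the known reductions use an unbounded number of pieces. In 1999 Blondel and Tsitsiklis considered the smallest nonlinear case, two linear maps selected by the sign of one linear form. They proved that stability is NP-hard and left its decidability open.
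We prove that it is undecidable. This holds in a fixed dimension, for continuous maps, and already for the scalar recurrence $y_t=\max(0,w_1y_{t-1}+\dots+w_Ny_{t-N})$.
The main step folds an arbitrary recurrent network into one such recurrence, so that every run, from any initial state, soon encodes a run of the network. Parts of the proof resemble backward under-approximation, in the style of Sufficient Incorrectness Logic.
We also obtain that the growth rate of a two-piece system cannot be approximated, that stability of saturated linear systems is undecidable in a fixed dimension, and that termination over the reals is undecidable for linear loops with a single maximum.
\end{abstract}

\maketitle

\section{Introduction}

Whether all executions of a system come to rest is a basic question in both control theory and program verification. For linear dynamics it is well understood. Stability is determined by the spectrum, and termination of affine loops is decidable over the reals~\cite{Tiwari}, the rationals~\cite{Braverman} and the integers~\cite{HOW}. Over the reals, decidability has recently been extended to all single-path loops given by linear inequalities~\cite{KOW}.

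Branching changes the picture. In the 1990s it was shown that piecewise affine maps and recurrent neural networks can simulate Turing machines~\cite{Moore,KCG,SS95}. These simulations start from one well-formed state. Stability concerns \emph{all} initial states, most of which encode nothing. Blondel et al.~\cite{BBKPT,BBKT} overcame this obstacle by means of Hooper's theorem~\cite{Hooper}, and proved stability undecidable for piecewise affine and for saturated linear systems. In their reductions the number of pieces grows with the simulated machine. This leaves a wide gap between one piece and arbitrarily many.

\subsection{The Two Half-Space Problem}

Blondel and Tsitsiklis~\cite{BT99} studied the first case in this gap:
\begin{equation}\label{eq:two}
x_{t+1}=\begin{cases}A_1x_t&\text{if } c^\top x_t\ge 0,\\ A_0x_t&\text{if } c^\top x_t<0,\end{cases}
\qquad x_t\in\R^n,
\end{equation}
where $A_0$, $A_1$ and $c$ are rational. They proved that it is NP-hard to decide whether the origin is globally asymptotically stable. To our knowledge, it has remained open whether any algorithm exists.

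We show that none exists, even for a very special form of~\eqref{eq:two}. A \emph{neuron} is a recurrence
\begin{equation}\label{eq:neuron}
y_t=\max(0,\;w_1y_{t-1}+\dots+w_Ny_{t-N}).
\end{equation}
On the vector of its last $N$ outputs, it acts as a system~\eqref{eq:two} that is continuous and in which $A_1-A_0$ has rank at most one. We find a constant $N$ for which no algorithm can distinguish neurons whose runs all reach zero in bounded time from neurons with an exponentially growing run.

\subsection{Why Is One Sign Test Difficult?}

\subsubsection{Neurons and networks}
A neuron can imitate a network by producing the values of the nodes one after another. However, it has no clock: the same weights act at every instant. From an arbitrary initial state, many shifted copies of the computation are superposed, and they interfere in the one available test. A reduction has to show that this interference never sustains a run.

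\subsubsection{Neurons and backward under-approximation}\label{sec:example}
Our handling of interference resembles the central idea of Sufficient Incorrectness Logic (SIL), due to Ascari, Bruni, Gori and Logozzo~\cite{SIL}. One starts from an outcome, reasons backward, and keeps only a precondition that is \emph{sufficient} for it, discarding the other disjuncts.

Consider the neuron $y_t=\max(0,-2y_{t-1}+2y_{t-2}-2y_{t-3})$ on nonnegative states. The condition $y_{t-1}\ge y_{t-2}$ suffices for $y_t=0$, and $y_{t-2}\ge y_{t-1}$ suffices for $y_{t+1}=0$. Neither is a weakest precondition, but together they cover all states. Hence two consecutive outputs are never both positive: the neuron selects a phase by itself, as in the run $1,0,2,0,4,0,\dots$ The last weight is essential. Without it, $y_t=(\sqrt3-1)^t$ is a run that never selects a phase.

Our construction generalizes this example. The weakest precondition for a zero output is a large disjunction over sign patterns. We replace it by conditions that mention only the position of one large earlier output, and we prove that three such positions account for all the interference.

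\subsection{Contributions}

Figure~\ref{fig:map} places the main result among the known ones. Section~\ref{sec:related} discusses related work and Section~\ref{sec:background} fixes notation. The contributions are then as follows.
\begin{itemize}
\item In Section~\ref{sec:fold}, we fold any recurrent network into a single neuron. The simulation holds from all initial states and becomes exact after a bounded transient.
\item In Section~\ref{sec:fixed}, we reduce the mortality of Turing machines to a question about networks of one fixed shape. Only the weights depend on the machine.
\item In Section~\ref{sec:results}, we deduce that the two half-space problem is undecidable, and we derive the consequences for growth rates, saturated systems and loop termination.
\end{itemize}
Section~\ref{sec:conc} lists what remains open. The proofs are in Appendix~\ref{sec:proofs}.

\begin{figure}[t]
\centering
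\begin{tabular}{l|lll}
System & Pieces & Dimension & Stability\\\hline
Linear & one & any & decidable\\
Piecewise affine~\cite{BBKPT} & unbounded & $2$ & undecidable\\
Saturated linear~\cite{BBKT} & unbounded & unbounded & undecidable\\
Two half-spaces~\cite{BT99} & two & unbounded & NP-hard\\
\textbf{Neuron (this paper)} & \textbf{two} & \textbf{fixed} & \textbf{undecidable}
\end{tabular}
\caption{Stability of discrete-time systems, by number of pieces and dimension.}
\Description{A table comparing decidability results for stability.}
\label{fig:map}
\end{figure}

\section{Related Work}\label{sec:related}

The closest results are those of Figure~\ref{fig:map}. From~\cite{BBKPT,BBKT} we take the strategy of reducing from a mortality problem and sending ill-formed states to the origin. The encoding of tapes by real numbers in Section~\ref{sec:planar} is standard~\cite{Moore,KCG,SS95}. Storing a program in the digits of a weight is an idea of Siegelmann and Sontag~\cite{SS94}. What we add is the folding theorem, together with an interpreter that is correct from every initial state.

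Ben-Amram, Genaim and Masud~\cite{BGM} proved that termination of \emph{integer} loops is undecidable for deterministic updates with two linear pieces. Their result concerns discrete states and does not address stability. Corollary~\ref{cor:loops} treats real states, a continuous update and a fixed number of variables. It complements the decidability of single-path constraint loops over the reals, proved in dimension two by Guilmant et al.~\cite{GLOW} and in general by Karimov, Ouaknine and Worrell~\cite{KOW}. See~\cite{survey} for a survey of this area.

When the choice between $A_0$ and $A_1$ is free, boundedness of all trajectories is undecidable~\cite{BT00}. The growth rate is then the joint spectral radius, which can be approximated to any precision~\cite{Jungers}. Corollary~\ref{cor:growth} shows that approximation is impossible when the state makes the choice.

Threshold units with memory go back to Caianiello~\cite{Caianiello}. Emulating many nodes by one node with delays is known in reservoir computing~\cite{Appeltant}, and Stelzer et al.~\cite{Stelzer} fold a deep network into one neuron by modulating its feedback in time. Our weights are constant and there is no external signal, so synchronization has to come from the dynamics. Our time slots form a $B_3$ set in the sense of additive number theory~\cite{BC}.

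Recurrent sets were introduced as witnesses of non-termination by Gupta et al.~\cite{Gupta}. Their connection with backward under-approximate triples is developed by Raad, Vanegue and O'Hearn~\cite{RVO}. We use the triple notation of~\cite{SIL}, but none of its theorems.

\section{Background}\label{sec:background}

\subsection{Neurons and Networks}

We use two activations, the \emph{ramp} $u^+=\max(0,u)$ and the \emph{saturation} $\sigma(u)=\min(1,u^+)$. The letter $\alpha$ denotes either one, applied coordinatewise, and $I_\alpha$ is its range.

The \emph{$\alpha$-neuron} with weights $w\in\Q^N$ is the recurrence
\[
y_t=\alpha(a_t),\qquad a_t=\sum_{d=1}^N w_d\,y_{t-d}\qquad(t\ge0).
\]
A \emph{run} is a solution $(y_t)_{t\ge -N}$, with arbitrary real initial values. The neuron is \emph{nilpotent} if there is a $T$ such that every run vanishes for all $t\ge T$.

A \emph{network} consists of disjoint finite layers $V_0,\dots,V_{h-1}$ of nodes and matrices $W_s\in\Q^{V_{s+1}\times V_s}$. Layer indices are read modulo $h$. Its \emph{shape} is the list of layer sizes. An \emph{$\alpha$-run} is a sequence $(X_s)_{s\ge0}$ with $X_s\in I_\alpha^{V_s}$ and $X_{s+1}=\alpha(W_sX_s)$.

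A map on $\R^n$ that fixes the origin is \emph{stable} if the origin is Lyapunov stable and all trajectories converge to it. It is \emph{mortal} if every trajectory reaches the origin, and \emph{nilpotent} if some iterate is identically zero.

\subsection{Circuits}

A \emph{circuit} is an expression built from variables and rational constants by sums, rational multiples, $\max$ and $\min$. Its \emph{shape} is the expression with the values of the constants erased. It is \emph{homogeneous} if it has no additive constants. For a circuit $G(x)$, we obtain a homogeneous circuit $\widehat G(z,x)$ by replacing each additive constant $\kappa$ with $\kappa z$. Then $\widehat G(z,x)=z\,G(x/z)$ for $z>0$.

\begin{lemma}[Circuits as networks]\label{lem:circuit}
Let $F$ be a tuple of homogeneous circuits that maps a rational box $\prod_{i=1}^k[0,b_i]$ into itself, where all $b_i>0$, and let $D=\operatorname{diag}(b_1,\dots,b_k)$. One can compute a network with $|V_0|=k$, whose shape depends only on that of $F$, such that:
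\begin{enumerate}
\item every ramp run satisfies $DX_h=F(DX_0)$;
\item for $X_0\in[0,1]^k$, the ramp run and the $\sigma$-run from $X_0$ coincide.
\end{enumerate}
\end{lemma}

To select among several values we use the following identity. If $B,\eta>0$, $\mu_j\ge0$, $|f_j|\le B$, and $\mu_i\le-\eta$ for all $i\ne j$, then
\begin{equation}\label{eq:select}
\max_i\ \min\bigl(f_i,\;B+2B\mu_i/\eta\bigr)=f_j .
\end{equation}
Indeed, the $j$-th term equals $f_j$ and every other term is at most $-B$.

\subsection{Sufficient Preconditions}

A SIL triple $\triple{P}{\mathsf r}{Q}$ is valid if from each state of $P$ the command $\mathsf r$ can reach a state of $Q$~\cite{SIL}. Validity is preserved by shrinking $P$, and by taking unions of preconditions. A \emph{recurrent set} of the loop \texttt{while b do c} is a nonempty $P$ such that $\triple{P}{\mathtt{b?;c}}{P}$ is valid. A loop has an infinite execution if and only if it has a recurrent set.

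\subsection{Mortality of Turing Machines}

A configuration of a deterministic one-tape machine consists of a state and an arbitrary bi-infinite tape, with the head at the origin. The machine is \emph{mortal} if it halts from every configuration, and \emph{immortal} otherwise.

\begin{theorem}[Hooper~\cite{Hooper}]\label{thm:hooper}
It is undecidable whether a given Turing machine is mortal.
\end{theorem}

The configurations that survive $n$ steps form a decreasing sequence of closed subsets of a compact space. Hence a mortal machine halts within a number of steps that does not depend on the configuration. So mortality is recursively enumerable, and by Theorem~\ref{thm:hooper} immortality is not.

\section{Folding a Network into a Neuron}\label{sec:fold}

\subsection{Rationale}

We give each node a time slot in a periodic schedule. The slots are spaced so that the delay between two of them identifies both. An edge of the network can then be implemented by the weight at the corresponding delay. Every delay that never separates two slots receives a large negative weight.

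Delays cannot distinguish the schedule from its mirror image, in which the neuron simulates the \emph{transposed} network. We therefore first modify the network so that its transpose always dies.

\subsection{The Construction}

Let $k=|V_0|$. At the end of the cycle, just before it returns to $V_0$, we insert two further steps, with matrices
\begin{equation}\label{eq:gadget}
U=\begin{pmatrix}I_k\\-\mathbf 1^\top\end{pmatrix},\qquad U'=\begin{pmatrix}I_k&\mathbf 1\end{pmatrix}.
\end{equation}
For $x\in I_\alpha^k$ we have $\alpha(Ux)=(x,0)$ and $\alpha(U'(x,0))=x$. So the map from one visit of $V_0$ to the next is unchanged. We also add identity steps, if needed, to make $h\ge4$. We call the resulting network \emph{prepared}.

Fix a prepared network. Assign distinct powers of four $p_v\in\{1,4,16,\dots\}$ to its nodes, and let $p$ be the largest. Define
\[
q=3p+1,\qquad \omega=hq,\qquad L=q+p,\qquad N=4L .
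\]
Note that $3L<\omega$. The \emph{slot} of $v\in V_s$ is the residue $\pi_v=sq+p_v\in\Z_\omega$. Let $\Pi$ be the set of slots and let $\Delta=\Pi-\Pi$. When we write that an integer belongs to a subset of $\Z_\omega$, we mean its residue.

\begin{lemma}[Slots are independent]\label{lem:slots}
If $\pi_a+\pi_b+\pi_c=\pi_d+\pi_e+\pi_f$ in $\Z_\omega$, then $\{a,b,c\}=\{d,e,f\}$ as multisets. In particular, if $\pi_v-\pi_u=\pi_{v'}-\pi_{u'}$ and $u'\ne v'$, then $(u,v)=(u',v')$.
\end{lemma}

For $u\in V_s$ and $v\in V_{s+1}$, put $d(u,v)=q+p_v-p_u$. This delay lies in $[1,L]$ and is congruent to $\pi_v-\pi_u$, so different pairs have different delays. Let $C$ be one plus the sum of all positive entries of all the $W_s$. For $1\le d\le N$, define
\begin{equation}\label{eq:weights}
w_d=\begin{cases}
W_s(v,u)&\text{if } d=d(u,v)\text{ with }u\in V_s,\ v\in V_{s+1},\\
-C^N&\text{if } d\notin\Delta,\\
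0&\text{otherwise.}
\end{cases}
\end{equation}
As in Section~\ref{sec:example}, inhibition outlasts excitation: positive weights occur only at delays up to $L$, while negative ones extend up to $4L$.

The \emph{encoding} of a network run $X$ is the sequence with $y_{sq+p_v}=X_s(v)$ for $s\ge0$ and $v\in V_s$, and with $y_t=0$ at all other times.

\subsection{Sufficient Conditions for Silence}

Write $E_t=\sum_d w_d^+\,y_{t-d}$ for the excitation at time $t$. A sequence $(y_t)_{t\ge-N}$ is \emph{tame} if it is nonnegative and $y_t\le E_t$ for all $t\ge L$. Nonnegative runs of the neuron are tame, and so are encodings.

For $j\ge0$, the $j$-th \emph{window} is $[jL,(j+1)L)$. Its \emph{witness} $t_j$ is the first position at which $y$ attains its maximum over the window. The next lemma discards everything about a window except its witness.

\begin{lemma}[One witness suffices]\label{lem:witness}
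Let $y$ be tame and let $t\ge(j+1)L$.
\begin{enumerate}
\item If $y_{t_j}=0$, then $y_t=0$ and $a_t\le0$.
\item If $t<(j+4)L$ and $t-t_j\notin\Delta$, then $a_t\le0$.
\end{enumerate}
\end{lemma}

For a run, these are sufficient preconditions for the outcome $y_t=0$. It remains to see that they cover enough cases. A \emph{frame} is a subset of $\Z_\omega$ of the form $c+\Pi$ or $c-\Pi$.

\begin{lemma}[Three residues fix the frame]\label{lem:frames}
Let $r_1,r_2,r_3$ be distinct residues.
\begin{enumerate}
\item If their pairwise differences lie in $\Delta$, then some frame contains all three.
\item If a frame $\Phi$ contains all three and $r\notin\Phi$, then $r-r_i\notin\Delta$ for some $i$.
\end{enumerate}
\end{lemma}

Inside a frame there is no interference.

\begin{lemma}[Dynamics in a frame]\label{lem:inside}
Let $c,s\in\Z$. Suppose that all nonzero terms among $y_{t-N},\dots,y_{t-1}$ occur at times in the frame $\Phi$.
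\begin{enumerate}
\item If $\Phi=c+\Pi$ and $t=c+(s+1)q+p_v$ with $v\in V_{s+1}$, then
$a_t=\sum_{u\in V_s}W_s(v,u)\,y_{c+sq+p_u}$.
\item If $\Phi=c-\Pi$ and $t=c-sq-p_u$ with $u\in V_s$, then
$a_t=\sum_{v\in V_{s+1}}W_s(v,u)\,y_{c-(s+1)q-p_v}$.
\end{enumerate}
\end{lemma}

\subsection{Correctness and Completeness}

The witnesses of three consecutive windows determine a frame and silence every time outside it in the next window. The next witness thus lies in the same frame, and the argument repeats. In a mirrored frame, the steps~\eqref{eq:gadget} erase all activity. This gives:

\begin{theorem}[Folding]\label{thm:fold}
For either activation $\alpha$, a prepared network and the neuron~\eqref{eq:weights} are related as follows.
\begin{enumerate}
\item The encoding of any $\alpha$-run of the network satisfies $y_t=\alpha(a_t)$ for all $t\ge3L$.
\item There is a $T_0$ such that every run $y$ of the $\alpha$-neuron has a shift $(y_{c+t})_{t\ge0}$, with $0\le c\le T_0$, that is the encoding of an $\alpha$-run of the network.
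\end{enumerate}
The order $N$ depends only on the shape of the network.
\end{theorem}

\section{A Network of Fixed Shape}\label{sec:fixed}

We transform a machine $\TM$ in three stages. We may assume that it has at least one transition. A loop is \emph{uniformly terminating} if its number of iterations is bounded over all real initial states.

\subsection{From Machines to Planar Loops}\label{sec:planar}

The two halves of the tape are stored as two real numbers, with gaps between the digits.

\begin{proposition}[Planar loop]\label{prop:planar}
From $\TM$ one can compute a rational $\varepsilon>0$ and functions $H,f_1,f_2:\R^2\to\R$, each a maximum of minima of affine forms with dyadic coefficients, such that the loop
\[
\texttt{while } H(\xi)\ge0 \texttt{ do } \xi:=(f_1(\xi),f_2(\xi))
\]
is uniformly terminating if $\TM$ is mortal. If $\TM$ is immortal, the loop has an infinite execution inside $[0,1]^2$ along which $H\ge\varepsilon$.
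\end{proposition}

\subsection{An Interpreter of Fixed Shape}

The size of these functions grows with $\TM$, but they can be evaluated by a straight-line program on seven registers. We store this program in the digits of one constant and execute one instruction per iteration. An arbitrary initial state may contain an arbitrary, even infinite, program. A timer therefore forces the intended program to be reloaded within a bounded number of steps.

\begin{proposition}[Fixed loop]\label{prop:interpreter}
From $\TM$ one can compute a rational $B>0$ and circuits $\Gamma:\R^9\to\R$ and $G:\R^9\to[-B,B]^9$, whose shapes do not depend on $\TM$, such that the loop
\[
\texttt{while } \Gamma(x)\ge0 \texttt{ do } x:=G(x)
\]
is uniformly terminating if $\TM$ is mortal. If $\TM$ is immortal, the loop has an infinite execution along which $\Gamma\ge1$.
\end{proposition}

\subsection{Removing the Guard}

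We want a failure of the guard to send the state to zero. A continuous map cannot do this abruptly, and a partial reduction of the state would corrupt the computation. We add a scale $z\ge0$ and an alarm $g\ge0$, and define $F(z,g,x)=(z',g',x')$ by
\begin{equation}\label{eq:F}
z'=\min\bigl(z,(2z-g)^+\bigr),\qquad
g'=\min\bigl(2z,\;2g+2(z-\widehat\Gamma(z,x))^+\bigr),\qquad
x'=\widehat G(z,x).
\end{equation}
While $g\le z$, the scale is unchanged and $x/z$ is updated exactly. A single sufficient precondition takes care of all the remaining states:
\begin{equation}\label{eq:kill}
\triple{g>z\ \lor\ \widehat\Gamma(z,x)<0}{F;F}{z=0}.
\end{equation}

\begin{proposition}[Fixed network]\label{prop:network}
From $\TM$ one can compute a prepared network, whose shape does not depend on $\TM$, such that:
\begin{enumerate}
\item if $\TM$ is mortal, there is a $T$ with $X_T=0$ for every ramp run and every $\sigma$-run;
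\item if $\TM$ is immortal, there are a node $v\in V_0$ and a sequence $X$, which is both a ramp run and a $\sigma$-run, with $X_{hs}(v)=1$ for all $s\ge0$.
\end{enumerate}
\end{proposition}

\section{Stability and Termination}\label{sec:results}

Folding the network of Proposition~\ref{prop:network} yields the main theorem.

\begin{theorem}[One neuron suffices]\label{thm:main}
There is a constant $N$ such that from any Turing machine $\TM$ one can compute $w\in\Q^N$ with the following properties, for both activations.
\begin{enumerate}
\item If $\TM$ is mortal, the neuron with weights $w$ is nilpotent.
\item If $\TM$ is immortal, it has a run with values in $[0,1]$ and $\inf_{t\ge0}(y_{t-1}+\dots+y_{t-N})>0$.
\end{enumerate}
\end{theorem}

Throughout this section, $N$ is this constant.

\subsection{Two-Piece Linear Systems}

\begin{corollary}[The two half-space problem is undecidable]\label{cor:two}
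For systems~\eqref{eq:two} of dimension $N$, each of the following is undecidable: stability, convergence of all trajectories to the origin, boundedness of all trajectories, mortality and nilpotence. This holds even if $A_0$ is a fixed nilpotent matrix and $A_1=A_0+e_1c^\top$, so that the map is continuous.
\end{corollary}

The \emph{growth rate} of a system is the supremum of $\limsup_t\|x_t\|^{1/t}$ over its trajectories.

\begin{corollary}[The growth rate cannot be approximated]\label{cor:growth}
For every rational $\lambda>0$, no algorithm distinguishes the systems of Corollary~\ref{cor:two} with growth rate $0$ from those with growth rate at least $\lambda$.
\end{corollary}

\subsection{Saturated Linear Systems}

The next statement sharpens the theorem of~\cite{BBKT}, where the dimension is part of the input.

\begin{corollary}[Saturation in fixed dimension]\label{cor:sat}
Stability, convergence of all trajectories to the origin, mortality and nilpotence are undecidable for the systems $x_{t+1}=\sigma(Ax_t)$, where $A$ is a rational $N\times N$ companion matrix.
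\end{corollary}

\subsection{Linear Loops}

\begin{corollary}[One maximum in a loop]\label{cor:loops}
Given $w\in\Q^N$, it is undecidable whether the loop
\[
\texttt{while } x_1+\dots+x_N\ge1 \texttt{ do } x:=\bigl(\max(0,w^\top x),\,x_1,\dots,x_{N-1}\bigr)
\]
terminates from every state in $\R^N$. The non-terminating instances are not recursively enumerable, and some of them have no semialgebraic recurrent set.
\end{corollary}

Thus no sound and effective proof system, whether based on SIL triples or not, proves the non-termination of all such loops that fail to terminate.

\section{Conclusion and Future Work}\label{sec:conc}

One sign test is enough to make the global behaviour of a linear system undecidable. We showed that a neuron synchronizes itself from every initial state, by covering all interference with a few sufficient preconditions for silence. The resulting boundaries are:
\begin{description}
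\item[One piece vs two:] stability is decidable for one linear map, and undecidable for two maps that agree on the hyperplane separating them.
\item[One path vs two:] termination over the reals is decidable for one path~\cite{KOW}, and undecidable for two.
\item[Free vs state-dependent switching:] the growth rate can be approximated in the first case and not in the second.
\end{description}

\subsection{Future Work}

Our constant $N$ is very large, and we do not know the least dimension in which the two half-space problem is undecidable. The proof does not cover continuous time. It also does not cover a single symmetric saturation with range $[-1,1]$, where the dynamics near the origin is linear. Finally, the infinite runs we construct may be irrational, so Corollary~\ref{cor:loops} is claimed only over the reals.

\appendix
\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Section~\ref{sec:background}}

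\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
By homogeneity, $F$ maps $\R_{\ge0}^k$ into itself. Rewrite it with $\max(a,b)=a+(b-a)^+$ and $\min(a,b)=a-(a-b)^+$, and evaluate one operation per layer. Each intermediate value $a$ is carried by two nodes holding $a^+$ and $(-a)^+$, whose difference is $a$. The last step writes $F^+=F$ to $V_0$. The shape of this network depends only on that of $F$.

Dividing the incoming weights of a node by a positive number, and multiplying its outgoing weights by the same number, only rescales that node in ramp runs. Rescale the $i$-th node of $V_0$ by $b_i$, which gives~(1). Rescale every other node by a positive rational upper bound for its values on inputs from the box. Such a bound is computable from the weights. Since the box is invariant, a ramp run from $[0,1]^k$ now has all its values in $[0,1]$. This gives~(2).
\end{proof}

\subsection{Proofs of Section~\ref{sec:fold}}

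\begin{proof}[Proof of Lemma~\ref{lem:slots}]
Reduce modulo $q$. Both $p_a+p_b+p_c$ and $p_d+p_e+p_f$ lie in $[0,q)$, so they are equal. Adding three powers of four produces no carry in base four, so the multisets agree.

For the second claim, add $\pi_u$ to both sides of $\pi_v+\pi_{u'}=\pi_{v'}+\pi_u$. We obtain $\{v,u'\}=\{v',u\}$. Since $v'\ne u'$, it follows that $v'=v$ and $u'=u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
The positive weights have delays at most $L$ and sum to less than $C$. Hence $E_t\le C\max(y_{t-L},\dots,y_{t-1})$. Let $t'\ge L$ and let $M$ be the maximum of $y$ on $[t'-L,t')$. Induction on $t$ gives
\begin{equation}\label{eq:growth}
y_t\le E_t\le C^{\,t-t'+1}M\qquad(t\ge t').
\end{equation}
Take $t'=(j+1)L$, so that $M=y_{t_j}$. Since $a_t\le E_t$, claim~(1) follows.

In claim~(2) we have $1\le t-t_j<4L=N$, so the weight at delay $t-t_j$ is $-C^N$. Also $t-t'+1\le3L\le N$. Therefore $a_t\le E_t-C^Ny_{t_j}\le0$.
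\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frames}]
(1) Write $r_2-r_1=\pi_a-\pi_b$, $r_3-r_2=\pi_c-\pi_d$ and $r_3-r_1=\pi_e-\pi_f$. The residues are distinct, so $a\ne b$ and $c\ne d$. Lemma~\ref{lem:slots} gives $\{a,c,f\}=\{b,d,e\}$, and thus $a\in\{d,e\}$.

\proofcase{$a=d$} With $\gamma=r_1-\pi_b$, we have $(r_1,r_2,r_3)=(\gamma+\pi_b,\gamma+\pi_a,\gamma+\pi_c)$.

\proofcase{$a=e$} Then $\{c,f\}=\{b,d\}$, so $c=b$. With $\gamma=r_1+\pi_a$, we have $(r_1,r_2,r_3)=(\gamma-\pi_a,\gamma-\pi_b,\gamma-\pi_d)$.

\smallskip
(2) Since $\Delta=-\Delta$, we may translate and reflect to assume $\Phi=\Pi$. Write $r_i=\pi_{v_i}$, with $v_1,v_2,v_3$ distinct. Suppose that $r=\pi_{v_i}+\pi_{a_i}-\pi_{b_i}$ for $i=1,2,3$. As $r\notin\Pi$, we have $b_1\notin\{v_1,a_1\}$.

Comparing $i=1$ with $i=2$ gives $\{v_1,a_1,b_2\}=\{v_2,a_2,b_1\}$. Hence $b_1=b_2$, so $\{v_1,a_1\}=\{v_2,a_2\}$, and so $a_1=v_2$. Comparing $i=1$ with $i=3$ gives $a_1=v_3$ in the same way. This is a contradiction.
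\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inside}]
(1) A nonzero term $w_dy_{t-d}$ has $t-d\equiv c+\pi_u$ for some node $u$. Then $d\equiv\pi_v-\pi_u\in\Delta$. Since $w_d\ne0$, we must have $d=d(u',v')$ for nodes $u',v'$ in consecutive layers. Lemma~\ref{lem:slots} gives $(u',v')=(u,v)$. So only the delays $d(u,v)$ with $u\in V_s$ contribute, and $t-d(u,v)=c+sq+p_u$.

(2) Now a nonzero term has $t-d\equiv c-\pi_v$ for some node $v$, so again $d\equiv\pi_v-\pi_u$. As before, only the delays $d(u,v)$ with $v\in V_{s+1}$ contribute, and $t-d(u,v)=c-(s+1)q-p_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
Since $3L<\omega$, the witnesses of three consecutive windows have distinct residues.

(1) Let $y$ be the encoding of $X$. It is tame: a nonzero $y_t$ with $t\ge L$ is an entry of $\alpha(W_sX_s)$ for some $s\ge0$, and this entry is at most $E_t$.

Let $t\ge3L$ lie in window $j+3$. If $t\in\Pi$, then $y_t=\alpha(a_t)$ by Lemma~\ref{lem:inside}(1). If $t\notin\Pi$, then $y_t=0$ and we must show $a_t\le0$. If $y$ vanishes at one of $t_j,t_{j+1},t_{j+2}$, this is Lemma~\ref{lem:witness}(1). Otherwise all three witnesses lie in $\Pi$. By Lemma~\ref{lem:frames}(2), one of them differs from $t$ by a residue outside $\Delta$, and Lemma~\ref{lem:witness}(2) applies.

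\smallskip
(2) After a shift by $N$, all values of the run lie in $I_\alpha$, so it is tame. If $y$ vanishes at one of $t_0,t_1,t_2$, it vanishes from time $3L$ on, and its tail encodes the zero run. Otherwise $a_{t_1}$ and $a_{t_2}$ are positive, and Lemma~\ref{lem:witness}(2) shows that the pairwise differences of $t_0,t_1,t_2$ lie in $\Delta$. By Lemma~\ref{lem:frames}(1), they belong to a frame $\Phi=c\pm\Pi$ with $0\le c<\omega$.

We claim that every $t\ge3L$ with $y_t>0$ lies in $\Phi$. We use induction on the window $j+3$ containing $t$. By Lemma~\ref{lem:witness}(1), $y$ is positive at $t_j,t_{j+1},t_{j+2}$. These witnesses lie in $\Phi$, by the choice of $\Phi$ or by the inductive hypothesis. If $t\notin\Phi$, then Lemmas~\ref{lem:frames}(2) and~\ref{lem:witness}(2) give $a_t\le0$, a contradiction. This proves the claim, so Lemma~\ref{lem:inside} applies at every time $t\ge3L+N$ in $\Phi$.

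\proofcase{$\Phi=c+\Pi$} Let $c'$ be the least integer with $c'\ge3L+N$ and $c'\equiv c\pmod\omega$. Put $X_s(v)=y_{c'+sq+p_v}$ for $v\in V_s$. By Lemma~\ref{lem:inside}(1), $X$ is an $\alpha$-run. By the claim, $(y_{c'+t})_{t\ge0}$ is its encoding.

\proofcase{$\Phi=c-\Pi$} For $s<0$ and $v\in V_s$, put $Y_s(v)=y_{c-sq-p_v}$. Time increases as $s$ decreases. Lemma~\ref{lem:inside}(2) gives $Y_s=\alpha(W_s^\top Y_{s+1})$ for all $s\le-s_0$, where $s_0$ does not depend on the run. Within the next $h+1$ steps, this recursion applies $U'^\top$ and then $U^\top$ to some $x\in I_\alpha^k$. Let $g=\alpha(\sum_ix_i)$. Then $g\ge x_i$ for all $i$, and
\[
\alpha(U'^\top x)=(x,g),\qquad \alpha\bigl(U^\top(x,g)\bigr)=\alpha(x-g\mathbf 1)=0 .
\]
All later vectors $Y_s$ are zero as well. By the claim, $y$ vanishes after a time that does not depend on the run, and its tail encodes the zero run.

\smallskip
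In every case the shift is bounded independently of $y$. Finally, $N=4(4p+1)$ depends only on the number of nodes.
\end{proof}

\subsection{Proofs of Section~\ref{sec:fixed}}

\begin{proof}[Proof of Proposition~\ref{prop:planar}]
\emph{Digits.} Number the states and tape symbols of $\TM$ by distinct digits $1,\dots,n$, and let $\beta>2n$ be a power of two. Put $\varphi_d(s)=(s+2d-1)/\beta$. The intervals $J_d=\varphi_d([0,1])$ lie in $[1/\beta,1-1/\beta]$ and are at distance at least $1/\beta$ from each other. For a word $u=d_1\cdots d_m$, let $\varphi_u=\varphi_{d_1}\circ\dots\circ\varphi_{d_m}$.

The \emph{code} of an infinite word is the unique point that lies in $\varphi_u([0,1])$ for all its prefixes $u$. Conversely, every real $s$ has a finite or infinite \emph{expansion}. It is $d$ followed by the expansion of $\varphi_d^{-1}(s)$ if $s\in J_d$, and it is empty if $s$ lies in no $J_d$. For $s\in[0,1]$, the expansion of $\varphi_u(s)$ is $u$ followed by that of $s$.

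\emph{Rules.} Write a configuration as a pair of infinite words. The first is the tape to the left of the head, read outward. The second is the state, followed by the tape from the head rightward. A transition that in state $k$ reads $a$, writes $a'$ and enters $k'$ gives one prefix-rewriting rule for each tape symbol $b$:
\[
(b,\;ka)\to(a'b,\;k')\quad\text{for a right move},\qquad
(b,\;ka)\to(\text{empty},\;k'ba')\quad\text{for a left move}.
\]
To a rule $(b,ka)\to(u,v)$ associate the box $R=\varphi_b([0,1])\times\varphi_{ka}([0,1])$ and the dyadic affine map
\[
f_R(\varphi_b(s),\varphi_{ka}(s'))=(\varphi_u(s),\varphi_v(s')),
\]
which sends $R$ into $[0,1]^2$. Let $\mu_R$ be the minimum of the four signed distances to the sides of $R$, so that $R=\{\mu_R\ge0\}$. On every other box, $\mu_R\le-\beta^{-2}$. Define
\[
H=\max_R\mu_R,\qquad f_i=\max_R\ \min\bigl((f_R)_i,\;1+2\beta^2\mu_R\bigr).
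\]
These functions have the required form. The guard $H\ge0$ holds exactly on the union of the boxes, and $(f_1,f_2)=f_R$ on $R$ by~\eqref{eq:select}.

\proofcase{$\TM$ immortal} The codes of the configurations of an infinite computation form an execution in $[0,1]^2$. Every code lies in $[1/\beta,1-1/\beta]$, so each of these points is at distance at least $\beta^{-3}$ from the sides of its box. Take $\varepsilon=\beta^{-3}$.

\proofcase{$\TM$ mortal} Suppose that the loop performs $T$ iterations from $\xi$. Then $T$ rules apply in succession to the pair of expansions of $\xi$. Extend any finite expansion to an infinite word; the same rules still apply. The only state digit that a rule matches is the first letter of the second word, and every rule writes that letter anew. So no other state digit of the initial pair is ever matched, and we may replace all of them by tape symbols. The result is a configuration on which $\TM$ runs for $T$ steps. Hence $T$ is bounded.
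\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interpreter}]
\emph{The program.} Use registers $r_1,\dots,r_7$ and the following fixed finite set of instructions:
\begin{gather*}
r_i:=0,\qquad r_i:=r_j,\qquad r_i:=r_i\pm1,\qquad r_i:=r_i\pm r_j,\qquad r_i:=r_i/2,\\
r_i:=\max(r_i,r_j),\qquad r_i:=\min(r_i,r_j).
\end{gather*}
A dyadic affine form in $(r_1,r_2)$ is computed in $r_7$ by clearing it, adding and subtracting repeatedly, and halving repeatedly. A minimum of such forms is accumulated in $r_6$, starting with a copy. In the same way we accumulate the maxima $H,f_1,f_2$ of Proposition~\ref{prop:planar} in $r_3,r_4,r_5$. Finally we copy $r_4,r_5$ to $r_1,r_2$.

This gives a program $e_1\cdots e_m$. If $\xi$ is the initial value of $(r_1,r_2)$, it leaves $H(\xi)$ in $r_3$ and $(f_1(\xi),f_2(\xi))$ in $(r_1,r_2)$. Every value it writes depends only on $\xi$. Compute $B_0\ge2$ such that all these values have absolute value at most $B_0-1$ when $\xi\in[0,1]^2$.

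\emph{The loop.} Treat the instructions and an end marker $\#$ as digits, in a fixed base $\beta_0$. Let $\psi_e$ be the corresponding maps, defined like $\varphi_d$ above. Let $\mu_e(\rho)$ be the minimum of the two signed distances from $\rho$ to the endpoints of $\psi_e([0,1])$. Put $\theta=\psi_{e_1\cdots e_m\#}(1/2)$.

The state is $x=(\rho,\tau,r)\in\R^9$, where $\rho$ holds the remaining program and $\tau$ is the timer. Define
\[
G_e(x)=(\psi_e^{-1}(\rho),\;\tau+1,\;e(r))\quad(e\ne\#),\qquad G_\#(x)=(\theta,0,r),
\]
\[
\Gamma_0(x)=\min\Bigl(\tau+1,\ \ m+1-\tau,\ \ \min_i(B_0-|r_i|),\ \
\max\bigl(\max_{e\ne\#}\mu_e(\rho),\ \min(\mu_\#(\rho),r_3)\bigr)\Bigr).
\]
The set $\{\Gamma_0\ge0\}$ is bounded. Compute a bound $B>0$ for the absolute values of all coordinates of all $G_e$ on this set. Define each coordinate of $G$ by the left-hand side of~\eqref{eq:select}, applied to the $G_e$ and $\mu_e$ with $\eta=1/\beta_0$, and then clamped to $[-B,B]$. Whenever $\Gamma_0(x)\ge0$, there is a unique $e$ with $\mu_e(\rho)\ge0$, and $G(x)=G_e(x)$. If $e=\#$, then moreover $r_3\ge0$.

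Let $\Gamma=\Gamma_0/\min(\varepsilon,\beta_0^{-2})$. The machine affects only the constants in $\Gamma$ and $G$, not their shapes.

\proofcase{$\TM$ mortal} The guard requires $-1\le\tau\le m+1$, so at most $m+3$ consecutive iterations have $e\ne\#$. After an iteration with $e=\#$, the loop either exits or executes exactly $e_1\cdots e_m$. The following $\#$ is executed only if $r_3\ge0$. So each $\#$ after the first completes one iteration of the planar loop on $(r_1,r_2)$. The number of those iterations is bounded, and hence so is the total.

\proofcase{$\TM$ immortal} Start with $\rho=\theta$ and $\tau=0$. Let $(r_1,r_2)$ be the first point of the execution given by Proposition~\ref{prop:planar}, and set the other registers to zero. The loop then repeats $e_1\cdots e_m\#$. Throughout, $0\le\tau\le m$ and $|r_i|\le B_0-1$. The current digit $e$ satisfies $\mu_e(\rho)\ge\beta_0^{-2}$, and $r_3\ge\varepsilon$ at each $\#$. Thus $\Gamma\ge1$ forever.
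\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:network}]
Consider the map~\eqref{eq:F}. We have $|\widehat G_i(z,x)|\le Bz$ for $z>0$, and by continuity also for $z=0$. Hence
\[
0\le z'\le z,\qquad 0\le g'\le2z,\qquad |x_i'|\le Bz .
\]
In particular, $F$ sends every state with $z=0$ to the origin.

If $g>z$ or $\widehat\Gamma(z,x)<0$, then $g'=2z\ge2z'$, so the next value of the scale is $0$. This proves~\eqref{eq:kill}.

\proofcase{$\TM$ mortal} Let $(z_i,g_i,x_i)$ be an orbit with $z_{n+2}>0$. The scale never increases, so $z_i>0$ for all $i\le n+2$. By~\eqref{eq:kill}, for all $i\le n$ we have $g_i\le z_i$ and $\widehat\Gamma(z_i,x_i)\ge0$. The first inequality gives $z_{i+1}=z_i$. Hence the points $x_i/z_0$ form an execution of the loop of Proposition~\ref{prop:interpreter} with $n+1$ iterations. So $n$ is bounded, and some iterate of $F$ is identically zero.

\proofcase{$\TM$ immortal} Start with $z=1$, $g=0$ and an execution along which $\Gamma\ge1$. Then $z=1$ and $g=0$ at all times.

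\smallskip
Finally, store $x$ in $18$ nonnegative coordinates, by reading it as a difference of two vectors and writing it as $(x^+,(-x)^+)$. Then $F$ becomes a tuple of homogeneous circuits on $\R_{\ge0}^{20}$, of fixed shape. It maps the box $[0,1]\times[0,2]\times[0,B]^{18}$ into itself. In the immortal case, the orbit above lies in this box from its first step on. Apply Lemma~\ref{lem:circuit}, prepare the resulting network, and let $v$ be the node that holds $z$.
\end{proof}

\subsection{Proofs of Section~\ref{sec:results}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply~\eqref{eq:weights} to the network of Proposition~\ref{prop:network}. Its shape is fixed, so $N$ is a constant.

If $\TM$ is mortal, all encodings of network runs vanish after a common time. By Theorem~\ref{thm:fold}(2), the neuron is nilpotent.

If $\TM$ is immortal, let $y$ be the encoding of the run in Proposition~\ref{prop:network}(2). It has values in $[0,1]$, and every interval $[t',t'+\omega)$ with $t'\ge0$ contains a time at which $y=1$. By~\eqref{eq:growth}, the maximum of $y$ on $[t'-L,t')$ is at least $C^{-\omega}$ for all $t'\ge L$. By Theorem~\ref{thm:fold}(1), the shift of $y$ by $3L$ is a run for both activations.
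\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:two} and~\ref{cor:growth}]
Let $A_0x=(0,x_1,\dots,x_{N-1})$, $c=w$ and $A_1=A_0+e_1w^\top$. The trajectories of~\eqref{eq:two} are then the sequences $x_t=(y_{t-1},\dots,y_{t-N})$, where $y$ is a run of the ramp neuron. Replacing each $w_d$ by $\lambda^dw_d$ replaces the runs $y_t$ by $\lambda^ty_t$.

Apply this replacement to the weights of Theorem~\ref{thm:main}. If $\TM$ is mortal, the map is nilpotent, so its growth rate is $0$. Being continuous, it is also stable, and it has all the other listed properties. If $\TM$ is immortal, some trajectory satisfies $\|x_t\|\ge\delta\lambda^t$ for all $t$, with $\delta>0$. The growth rate is then at least $\lambda$, and for $\lambda=2$ all the listed properties fail. Theorem~\ref{thm:hooper} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Take $A=A_0+e_1w^\top$. After one step the state lies in $[0,1]^N$, where $x\mapsto\sigma(Ax)$ is the map of the $\sigma$-neuron. By Theorem~\ref{thm:main}, this continuous map is nilpotent if $\TM$ is mortal. Otherwise it has a trajectory that stays away from the origin.
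\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
Take the weights of Theorem~\ref{thm:main}. If $\TM$ is mortal, iterating the body leads to the origin, where the guard fails. If $\TM$ is immortal, a large positive multiple of the run in Theorem~\ref{thm:main}(2) satisfies the guard forever. So the loop is non-terminating exactly when $\TM$ is immortal, and this property is not recursively enumerable.

Fix a first-order formula with real parameters. The statement that some choice of the parameters defines a recurrent set of a given loop is a sentence of the theory of real closed fields, and is therefore decidable by Tarski's theorem. If every non-terminating instance had a semialgebraic recurrent set, enumerating formulas would semi-decide non-termination. This is a contradiction.
\end{proof}

\end{document}
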